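\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\O{\mathcal O}
\def\M{\mathcal M}\def\N{\mathcal N}\def\P{\mathcal P}\def\B{\mathcal B}
\def\K{\mathcal K}\def\F{\mathcal F}\def\E{\mathcal E}\def\H{\mathcal H}
\def\D{\mathrm D}\def\an{\mathrm{an}}\def\reg{\mathrm{reg}}\def\sm{\mathrm{sm}}
\def\Bun{\mathrm{Bun}}\def\Loc{\mathrm{Loc}}\def\Nm{\mathrm{Nm}}\def\GL{\mathrm{GL}}
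\def\ad{\mathrm{ad}}\def\LS{\mathrm{LS}}\def\Hk{\mathrm{Hk}}\def\wt{\mathrm{wt}}
\def\tX{\widetilde X}\def\Simp{\mathscr S}

\title{Geometric Langlands duality for the Simpson gerbe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a geometric Langlands correspondence in $p$-adic non-abelian Hodge theory. For a curve $X$ of genus at least $2$ and a reductive group $G$, it identifies sheaves on the moduli stack of $v$-topological $\check G$-torsors on $X$ with sheaves on $T^*\Bun_G$ twisted by the Simpson gerbe. It holds over the generic locus of the Hitchin base for all $G$ and $p$, and over the locus of integral spectral curves for $\GL_n$. We also compare it with the \'etale theory: the Sen spectrum of any $p$-adic Hecke eigensheaf lies in the Hitchin fibre determined by the Sen operator of its eigenvalue.
\end{abstract}

\maketitle
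\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $Y$ be a smooth rigid variety over a complete algebraically closed extension $C$ of $\Q_p$. Bhatt and Zhang attach to $Y$ a $\mathbb G_m$-gerbe $\Simp$ on $T^*Y$, the \emph{Simpson gerbe}. Vector bundles for the $v$-topology of $Y$, which are Faltings' generalized representations \cite{Fal}, are Higgs bundles twisted by this gerbe \cite{Bha}. Rodr\'iguez Camargo \cite{RCCartier} used Cartier duality to identify the whole category $\D(T^*Y,\Simp)$ of twisted sheaves with solid quasi-coherent sheaves on the analytic Hodge--Tate stack of \cite{ALRS}. Thus $\D(T^*Y,\Simp)$ plays the role of the category of $D$-modules, and $v$-bundles play the role of local systems.

This raises two questions. The first is whether these categories satisfy Langlands duality when $Y$ is the stack $\Bun_G$ of $G$-bundles on a curve. The second comes from the fact that a $p$-adic \'etale local system defines a $v$-bundle, on the curve as well as on $\Bun_G$. One can therefore ask how such a duality is related to the usual \'etale Hecke eigensheaves. We answer the first question in Theorems \ref{IntroEquivalence} and \ref{IntroTransfer}, and the second, at the level of Sen spectra, in Theorem \ref{IntroSen}.

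\subsection{Content of the paper}

Let $X$ be a smooth projective connected curve of genus at least $2$ over $C$. Let $G$ and $\check G$ be dual connected reductive groups. Write $\M=T^*\Bun_G$ for the stack of Higgs bundles and $\Loc$ for the stack of $v$-topological $\check G$-torsors on $X$. Both map to the same Hitchin base $A$, the second by the characteristic polynomial of the Sen operator. Let $A^\diamond\subset A$ be the dense open locus of sections transversal to the discriminant.

\begin{theorem}[Theorem \ref{TheoMain} and Proposition \ref{PropHecke}]\label{IntroEquivalence}
There is an equivalence of categories
\[
\D(\Loc|_U)\xrightarrow{\ \sim\ }\D(T^*\Bun_G|_U,\Simp),
\]
given by a coherent kernel, in each of the following cases:
\begin{enumerate}
\item $G$ is arbitrary and $U=A^\diamond$;
\item $G=\GL_n$ and $U$ is the locus of integral spectral curves.
\end{enumerate}
For $\GL_n$, in degrees and weights prime to $n$, there is also such an equivalence between the stable loci over all reduced spectral curves. Over $A^\diamond$ the kernel satisfies the Hecke eigenproperty for the abelianized Hecke correspondences.
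\end{theorem}

The equivalence depends on a theta characteristic. In contrast with the $p$-adic Simpson correspondence \cite{Fal,HeuSimpson}, it needs neither a lift of $X$ nor an exponential. It follows from a result that holds over the entire Hitchin base.

\begin{theorem}[Theorems \ref{TheoSplitting} and \ref{TheoTransfer}]\label{IntroTransfer}
For every $G$, the Simpson gerbe on the smooth locus of $T^*\Bun_G$ splits \'etale locally on $A$. There is a torsor $\H$ over $A$ whose local sections both split this gerbe and identify $\Loc$ with the stack of $\check G$-Higgs bundles. As a consequence, every invertible Poincar\'e sheaf between the two Hitchin systems (Definition \ref{DefPoincare}), over any open $U\subset A$, induces an equivalence as in Theorem \ref{IntroEquivalence}.
\end{theorem}

The splittings are values of a Deligne pairing between an ordinary line bundle and a $v$-line bundle, which we construct for this purpose. We apply it on the cameral curve, to $v$-torsors whose Sen operator is the tautological form divided by the order of the Weyl group. This division makes the construction uniform in $G$ and $p$.

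For the comparison with the \'etale theory, let $\Lambda\subset C$ be a finite extension of $\Q_p$. A continuous representation $\sigma\colon\pi_1(X)\to\check G(\Lambda)$ defines a point of $\Loc$, hence a point $a(\sigma)\in A$.

\begin{theorem}[Theorem \ref{TheoSen} and Corollary \ref{CorSen}]\label{IntroSen}
Let $\F$ be a constructible Hecke eigensheaf on $\Bun_G$ with eigenvalue $\sigma$. Let $\mathcal U\subset\Bun_G$ be a connected open substack on which $\F$ is a shift of a non-zero local system $\mathbb L$. Then the Sen spectrum of $\mathbb L$ is contained in the Hitchin fibre $\M_{a(\sigma)}$. If $a(\sigma)\in A^\diamond$, it is the whole part of this fibre lying over $\mathcal U$.
\end{theorem}

In the last case $\mathbb L$ therefore has the same support in $T^*\mathcal U$ as the image of the skyscraper sheaf at $\sigma$ under Theorem \ref{IntroEquivalence}. This is a $p$-adic form of the prediction of Donagi and Pantev \cite{DP09} that non-abelian Hodge theory takes Hecke eigensheaves to sheaves on Hitchin fibres; see \cite{DPS} for complex examples. For the existence of eigensheaves see \cite{FGV,GR}.

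\begin{remark}[Earlier work]
The model for Theorem \ref{IntroEquivalence} is the correspondence for crystalline $D$-modules in characteristic $p$ of Bezrukavnikov--Braverman \cite{BB}, Groechenig \cite{Gro} and Chen--Zhu \cite{CZ}. The idea of twisting the classical limit, and of tracking the twist through the Liouville form, is theirs. The classical limit itself is an input, taken from \cite{DP12,CZ,Ari,MRV}. That $\Loc$ is a twist of the Higgs stack is a theorem of Heuer and Xu \cite{HX}; Section \ref{ssLoc} reproves the variant we need by their method and that of \cite{HeuSimpson}. The use of isolated points of Hecke fibres in Theorem \ref{IntroSen} comes from the work on nilpotent singular support in \cite{NY,AGKRRV}. To our knowledge the splitting of the Simpson gerbe, the equivalences and Theorem \ref{IntroSen} are new.
\end{remark}

\begin{remark}[Scope]
We do not prove an equivalence over all of $A$. We work with the classical truncation of $T^*\Bun_G$ and stay in its smooth locus, so the limit categories of \cite{Tod} are not treated. The identification with sheaves on a Hodge--Tate stack is proved in \cite{RCCartier} for varieties. For the stack $\Bun_G$ we take the twisted category as the definition of the automorphic side.
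\end{remark}

\subsection{Overview}

Section \ref{sPrelim} contains the $p$-adic geometry. After recalling Sen operators (\ref{ssSen}) and the Simpson gerbe (\ref{ssGerbe}), we prove purity for $v$-line bundles (\ref{ssPurity}), construct the Deligne pairing (\ref{ssDeligne}), and bound the Sen spectrum of a direct image (\ref{ssDirect}). Section \ref{sLanglands} applies this to Hitchin systems (\ref{ssHitchin}). We construct $\H$ in \ref{ssLoc} and the splittings in \ref{ssSplitting}, deduce the equivalences in \ref{ssEquivalence}, and treat \'etale eigensheaves in \ref{ssApplication}.

\subsection{Conventions}

Rigid spaces are adic spaces over $C$. We fix $\Z_p(1)\cong\Z_p$ to suppress Tate twists. We write $\nu\colon Y_v\to Y_{\text{\'et}}$ for the projection and $\O_v$ for the structure sheaf of $Y_v$. A $v$-bundle is \emph{analytic} if it is pulled back along $\nu$. Objects on a smooth stack are compatible systems on its smooth charts. We often omit analytification from the notation.

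We let $\D(Y)$ be the category of solid quasi-coherent sheaves \cite{And,RCdR}. We use only \'etale descent, base change and the projection formula for proper maps, and compatibility with the usual operations on coherent complexes. The reader may replace $\D$ by locally bounded coherent complexes throughout.

\section{Preliminaries}\label{sPrelim}

\subsection{Sen operators}\label{ssSen}

A \emph{toric chart} of a smooth affinoid $Y$ is a composite of rational embeddings and finite \'etale maps from $Y$ to the affinoid torus, with coordinates $z_1,\dots,z_d$. Extracting their $p$-power roots gives an affinoid perfectoid $\Z_p^d$-torsor $Y_\infty\to Y$. As a Banach module,
\begin{equation}\label{eqDecomposition}
\O(Y_\infty)=\widehat{\bigoplus}_{\alpha}\ \O(Y)z^\alpha,\qquad \alpha\in(\Z[1/p]\cap[0,1))^d .
\end{equation}
Commuting matrices $\theta_1,\dots,\theta_d\in p^2M_n(\O^+(Y))$ define a $v$-vector bundle $\LS(\theta)$. Its sections on $Y_\infty$ are $\O(Y_\infty)^n$, with the $i$-th generator $\gamma_i$ of $\Z_p^d$ acting by $\exp(\theta_i)\gamma_i$.

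\begin{theorem}[{\cite{RCSen}, \cite[\S4]{HeuSimpson}, \cite{HeuLine}}]\label{TheoSenOperator}
A $v$-vector bundle $V$ on a smooth rigid space $Y$ has a Higgs field $\theta_V\colon V\to V\otimes\Omega^1_Y$, the \emph{Sen operator}. It is natural in $V$ and $Y$, is compatible with tensor products, and has the following properties.
\begin{enumerate}
\item $\theta_V=0$ if and only if $V$ is analytic.
\item Given a toric chart, $V$ becomes isomorphic to some $\LS(\theta)$ after \'etale localization and replacing the coordinates by $p$-power roots. The Sen operator of $\LS(\theta)$ is $\sum\theta_i\,d\log z_i$.
\item If $V$ is induced by a torsor under $1+\O_v^{\circ\circ}$, then $\theta_V$ is the image of the logarithm of this torsor in $R^1\nu_*\O_v=\Omega^1_Y$.
\end{enumerate}
\end{theorem}

The \emph{Sen spectrum} of $V$ at $y\in Y(C)$ is the set of joint eigenvalues of $\theta_V$ in $T^*_yY$. The Sen spectrum of a $\Lambda$-local system $\mathbb L$ is that of $\mathbb L\otimes_\Lambda\O_v$. By the Tannakian formalism, a $v$-torsor $V$ under a reductive group has a Sen operator in $\ad(V)\otimes\Omega^1_Y$, and (1) holds for it.

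\begin{lemma}\label{LemTwist}
Let $z$ be a unit on $Y$, and let $\psi$ be an endomorphism of $V$ that is divisible by $p^2$ on some lattice. Twist $V$ by the $\Z_p$-torsor of $p$-power roots of $z$, with $\gamma\in\Z_p$ acting by $\exp(\gamma\psi)$. The result has Sen operator $\theta_V+\psi\,d\log z$.
\end{lemma}
\begin{proof}
Let $B$ be the quotient of $\O_Y[T]$ by the characteristic polynomial of $\psi$. Let $B'$ be the twist of $B$ by $\exp(\gamma T)$. By (2) and naturality, $B'$ has Sen operator $T\,d\log z$. The twist of $V$ is the quotient $V\otimes_BB'$ of $V\otimes B'$.
\end{proof}

\subsection{The Simpson gerbe}\label{ssGerbe}

\begin{definition}
For $\omega\in H^0(Y,\Omega^1_Y)$, let $\mathscr G(\omega)$ be the stack on $Y_{\text{\'et}}$ of $v$-line bundles with Sen operator $\omega$.
\end{definition}

By Theorem \ref{TheoSenOperator} this is a $\mathbb G_m$-gerbe, additive in $\omega$ and compatible with pullback. Its class is the image of $\omega$ under the boundary map from $\Omega^1_Y=R^1\nu_*\O_v^\times$ to $\O_Y^\times[2]$. For the Liouville form $\lambda$ on a cotangent bundle, $\Simp=\mathscr G(\lambda)$ is the Simpson gerbe, up to sign conventions \cite[\S3.4]{RCCartier}.

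For a $\mathbb G_m$-gerbe $\mathscr G$, the category $\D(Y,\mathscr G)$ of twisted sheaves is defined by \'etale descent. A splitting $\mathcal L$ of $\mathscr G$ gives an equivalence $-\otimes\mathcal L\colon\D(Y)\to\D(Y,\mathscr G)$. In particular a $\mathscr G(\omega)$-twisted line bundle is a $v$-line bundle with Sen operator $\omega$.

Let $\mathcal Y\to Y$ be a gerbe banded by a diagonalizable group $Z$. For a character $\chi$ of $Z$ we put $\D(\mathcal Y,\mathscr G)_\chi=\D(Y,\chi_*\mathcal Y\otimes\mathscr G)$. We let $\D(\mathcal Y,\mathscr G)$ be the product of these weight categories.

\subsection{Purity for $v$-line bundles}\label{ssPurity}

Let $\mathbb B$ be the closed unit disc and $\mathbb B^*=\mathbb B\setminus0$.

\begin{lemma}\label{LemPunctured}
Let $Y$ be a smooth affinoid. An analytic line bundle on $Y\times\mathbb B^*$ is trivial locally on $Y$.
\end{lemma}
\begin{proof}
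For a rank one point of $Y$ with completed residue field $k$, the ring $k\langle t^{\pm1}\rangle$ is principal. Approximating a generator on this fibre, we see that the line bundle is trivial on $Y\times\{|t|=1\}$ locally on $Y$. Glue it with the trivial bundle on $Y\times\{|t|\ge1\}\subset Y\times\mathbb P^1$. This gives a line bundle on $Y\times\mathbb A^{1,\an}$. By \cite[Corollary 5]{KST}, $\mathrm{Pic}(Y)=\mathrm{Pic}(Y\times\mathbb A^{1,\an})$ for a smooth affinoid $Y$.
\end{proof}

\begin{proposition}\label{PropPurity}
Let $Y$ be smooth and $Z\subset Y$ Zariski closed of codimension at least $2$. Restriction is an equivalence between the groupoids of $v$-line bundles on $Y$ and on $Y\setminus Z$.
\end{proposition}
\begin{proof}
We first treat analytic line bundles. Restriction is fully faithful by Hartogs' theorem, so extending a line bundle $L$ is a local problem near $Z$. By stratifying we may assume that $Z$ is smooth. By taking a tubular neighbourhood we may assume that $Y=Y_0\times\mathbb B^2$, with coordinates $s,t$ on $\mathbb B^2$, and $Z\subset Y_0\times0$.

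Apply Lemma \ref{LemPunctured} twice. After localizing on $Y_0$ and shrinking the radii, $L$ is trivial on $\{s\ne0\}$ and on $\{t\ne0\}$. The transition function is a unit on $Y_0\times(\mathbb B^*)^2$. On each fibre over $Y_0$, one monomial $s^at^b$ of its Laurent series dominates at all radii, and $(a,b)$ is locally constant on $Y_0$. Letting the radii tend to $0$ shows that the transition function is $s^at^b$ times a unit on $Y$. So $L$ is trivial off $Y_0\times0$, hence off $Z$ by Hartogs' theorem.

The Sen operator of a $v$-line bundle on $Y\setminus Z$ extends uniquely to a form $\omega$ on $Y$. Tensoring with local splittings of $\mathscr G(-\omega)$ reduces both assertions to the analytic case.
\end{proof}

\subsection{The Deligne pairing}\label{ssDeligne}

\begin{construction}\label{ConsNorm}
Let $D\to Y$ be finite locally free of degree $r$, with $Y$ smooth, and let $\N$ be a $v$-line bundle on $D$. An \emph{enumeration} of $D$ over a perfectoid space $Y'\to Y$ is a tuple $x_1,\dots,x_r\in D(Y')$ over $Y$ such that $\sum[x_i]$ is the cycle of the fibre at each geometric point. Enumerations are parametrized by a closed subspace of $D\times_Y\dots\times_YD$ that is finite and surjective over $Y$. So they exist $v$-locally.

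Given an enumeration, consider $\bigotimes x_i^*\N$. For a second enumeration $x'$, the closed loci $\{x'_i=x_{s(i)}\text{ for all }i\}$, for $s\in S_r$, form a $v$-cover of $Y'$. On each of them $s$ identifies the two tensor products. These identifications agree on overlaps and satisfy the cocycle condition, because permuting equal factors in a tensor product of line bundles is the identity.

We obtain a $v$-line bundle $\Nm_D\N$ on $Y$. It is additive in $\N$ and compatible with base change. It is the usual norm when $\N$ is analytic, since the norm of a unit $u$ is $\prod u(x_i)$. For relative divisors in a curve, concatenating enumerations gives $\Nm_{D+D'}=\Nm_D\otimes\Nm_{D'}$.
\end{construction}

Let $f\colon S\to Y$ be a smooth proper curve over a smooth base. The map $\Omega^2_S\to\Omega^1_{S/Y}\otimes f^*\Omega^1_Y$ and the Serre trace define $\int_f\colon H^1(S,\Omega^2_S)\to H^0(Y,\Omega^1_Y)$. By the residue formula, we can fix its sign so that
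\begin{equation}\label{eqIntegral}
\textstyle\int_f\omega\wedge c_1(\O(x))=x^*\omega
\end{equation}
for all $1$-forms $\omega$ on $S$ and sections $x$ of $f$.

\begin{proposition}\label{PropDeligne}
Let $Y$ be smooth, and let $f\colon S\to Y$ be flat and projective with Cohen--Macaulay fibres of pure dimension one. To an analytic line bundle $L$ and a $v$-line bundle $\N$ on $S$ one can attach a $v$-line bundle $\langle L,\N\rangle$ on $Y$, additively in each variable and compatibly with base change, such that:
\begin{enumerate}
\item for analytic $\N$ it is Deligne's pairing \cite[\S1.3]{Del};
\item $\langle\O(x),\N\rangle=x^*\N$ for a section $x$ in the smooth locus of $f$;
\item if $f$ is smooth, its Sen operator is $\int_f\theta_\N\wedge c_1(L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call $L$ \emph{positive} if it is relatively very ample and $R^1f_*L=0$. Assume this first. Let $V_L$ be the total space of $f_*L$. Let $V_L^\circ$ be the open subspace of sections that do not vanish identically on any component of the fibre. Its complement has codimension at least $2$ in each fibre. Let $\mathbb P^\circ\subset\mathbb P$ be the corresponding projectivizations.

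The universal divisor $D$ is finite and flat over $\mathbb P^\circ$. By Proposition \ref{PropPurity}, $\Nm_D\N$ extends to $\mathbb P$. The Sen operator of the extension is a $1$-form on a projective bundle, so it comes from $Y$. By Theorem \ref{TheoSenOperator} and GAGA, the extension is then, \'etale locally on $Y$, the tensor product of some $\O(k)$ with a pullback from $Y$. Hence the pullback of $\Nm_D\N$ to $V_L^\circ$ comes from $Y$, \'etale locally on $Y$.

Pullback of $v$-line bundles from $Y$ to $V_L^\circ$, or to a fibre product of such spaces, is fully faithful on isomorphisms. Indeed, two $v$-line bundles with isomorphic pullbacks have the same Sen operator, so they are locally isomorphic. Moreover all units on these spaces come from $Y$, by Hartogs' theorem and the constancy of units on $\mathbb A^{1,\an}$. Thus $\Nm_D\N$ descends uniquely from $V_L^\circ$ to $Y$. We call the result $\langle L,\N\rangle$.

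Uniqueness gives additivity in $\N$, base change and (1). Pulling back along the multiplication $V_L^\circ\times_YV_{L'}^\circ\to V^\circ_{L\otimes L'}$ gives additivity in $L$. It is associative and commutative, again by uniqueness. Every line bundle is locally on $Y$ a difference of positive ones, so the pairing extends to all $L$. For (2), pull back along $V_L^\circ\to V^\circ_{L(x)}$, with $L$ and $L(x)$ positive.

Both sides of (3) are additive in $L$, and the equality can be checked \'etale locally on a dense open subspace of $Y$. By Bertini's theorem we may then assume that $L$ is a product of powers of bundles $\O(x)$. We conclude by (2) and \eqref{eqIntegral}.
\end{proof}

Using dual bases, we extend the pairing to a torsor under a split torus and a $v$-torsor under the dual torus.

\subsection{Sen spectra of direct images}\label{ssDirect}

Let $Z$ be a smooth algebraic variety over $C$ and $\F$ a constructible $\Lambda$-complex on $Z$. Let $\E$ be a $v$-vector bundle on an \'etale open of $Z^\an$. Choose locally lattices $\F^+$ and $\E^+$. For $U$ quasi-compact and quasi-separated, consider the direct summand of
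\[
\Big(R\varprojlim_mR\Gamma\big(U_{\text{\'et}},\F^+\otimes^L_{\Z_p}\E^+/p^m\big)\Big)[1/p]
\]
on which $\Lambda$ acts through $C$. This defines a complex of \'etale sheaves $\mathcal C(\F,\E)$, independent of the lattices. We have $\mathcal C(\Lambda,\E)=R\nu_*\E$. For a local system $\mathbb L$ we have $\mathcal C(\F\otimes\mathbb L,\E)=\mathcal C(\F,\mathbb L\otimes_\Lambda\E)$.

\begin{lemma}\label{LemVanishing}
Let $Z\to Z_0\times\mathbb A^1$ be \'etale, with $Z_0$ smooth and $t$ the coordinate of $\mathbb A^1$. If $\F$ is pulled back from $Z_0$, then $\mathcal C(\F,\E)$ vanishes on the open locus where $\theta_\E(\partial_t)$ is invertible.
\end{lemma}
\begin{proof}
Put $z_d=1+p^kt$ with $k$ locally large. By Theorem \ref{TheoSenOperator}(2), after taking roots of the coordinates, the locus has a basis of \'etale affinoids $U$ of the following form. There is a map $U\to U_0$ to an affinoid \'etale over $Z_0^\an$ with toric chart $z_1,\dots,z_{d-1}$. The functions $z_1,\dots,z_d$ are a toric chart of $U$. Finally $\E|_U=\LS(\theta)$ with $\theta_d$ invertible. It suffices to show that the sections of $\mathcal C(\F,\E)$ over such a $U$ vanish.

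Consider the $\O(U_{0,\infty})$-linear operator $\Delta=\exp(\theta_d)\gamma_d-1$ on $\O(U_\infty)^n$. On the summand $\alpha$ of \eqref{eqDecomposition} it acts by $\zeta\exp(\theta_d)-1$, for a $p$-power root of unity $\zeta$. If $\zeta=1$ this is invertible by assumption. If $\zeta\ne1$ then $|\zeta-1|\ge|p|>|p^2|$, so it has an inverse of norm at most $|p|^{-1}$. Hence $\Delta$ is invertible, and $p^c\Delta^{-1}$ preserves $\O^+(U_\infty)^n$ for some $c$.

Let $y=\mathrm{Spa}(C',C'^+)$ be a geometric point of $U_0$, lifted to $U_{0,\infty}$. By \cite[2.6.1]{Hub}, the stalk at $y$ of the direct image of $\F^+\otimes^L\E^+/p^m$ is
\[
\F^+_y\otimes^L_{\Z_p}R\Gamma(U_y,\E^+/p^m).
\]
Computing with the perfectoid $\Z_p$-torsor $U_\infty\times_{U_{0,\infty}}y$, the second factor is almost isomorphic to the two-term complex given by $\Delta$ on $(\O^+(U_\infty)/p^m)^n\otimes_{\O^+(U_{0,\infty})}C'^+$. On this complex $p^c$ is null-homotopic, by means of $p^c\Delta^{-1}$. So the stalks lie in a bounded range of degrees and are killed by a fixed power of $p$, independently of $y$ and $m$. By the Leray spectral sequence, the cohomology of $U$ is killed by a power of $p$ independent of $m$. Now pass to the limit and invert $p$.
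\end{proof}

\begin{lemma}\label{LemNonvanishing}
If $0$ lies in the Sen spectrum of $\E$ at a $C$-point $z$, then $(R\nu_*\E)_z\ne0$.
\end{lemma}
\begin{proof}
Near $z$ write $\E=\LS(\theta)$ and compute with the Koszul complex of $\Z_p^d$. The summand $\alpha=0$ of \eqref{eqDecomposition} exhibits $\O^n/\sum\theta_i\O^n$ as a direct summand of $R^d\nu_*\E$. Its fibre at $z$ is non-zero.
\end{proof}

Now let $f\colon Z\to Y$ be a proper map of smooth varieties, $y\in Y(C)$ and $\zeta\in T_y^*Y$. Choose a $v$-line bundle $\E_\zeta$ on an \'etale neighbourhood of $y$ whose Sen operator at $y$ is $-\zeta$. Call a closed point $z\in f^{-1}(y)$ \emph{non-critical} if, \'etale locally near $z$, the complex $\F$ is pulled back along a smooth map $q$ such that $f^*\zeta$ is non-zero on $\ker d_zq$.

\begin{proposition}\label{PropDirect}
The following hold.
\begin{enumerate}
\item If all closed points of $f^{-1}(y)$ are non-critical, then $\mathcal C(Rf_*\F,\E_\zeta)_y=0$.
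\item Suppose that $\F$ is a shifted local system near $z\in f^{-1}(y)$, with $f^*\zeta$ in its Sen spectrum at $z$. If all other closed points in a Zariski neighbourhood of $z$ in $f^{-1}(y)$ are non-critical, then $\mathcal C(Rf_*\F,\E_\zeta)_y\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The primitive comparison theorem with constructible coefficients \cite[Theorem 3.13]{SchSurvey} says that $Rf_*$ almost commutes with tensoring a constructible $\mathbb F_p$-sheaf by $\O^+/p$. By d\'evissage and the projection formula, $\mathcal C(Rf_*\F,\E_\zeta)=Rf_*\mathcal C(\F,f^*\E_\zeta)$. By \cite[2.6.1]{Hub}, its stalk at $y$ is the cohomology of the restriction of $\mathcal C(\F,f^*\E_\zeta)$ to the fibre.

At a non-critical point, choose coordinates along the fibres of $q$ so that $f^*\zeta(\partial_t)\ne0$ for the last coordinate $t$. Lemma \ref{LemVanishing} shows that the restriction vanishes on a Zariski neighbourhood of that point in the fibre. This proves (1). In case (2), $z$ is an isolated point of the support of the restriction, with non-zero stalk by Lemma \ref{LemNonvanishing}. This stalk is then a direct summand of the cohomology.
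\end{proof}

\section{The Langlands correspondence}\label{sLanglands}

\subsection{Hitchin systems}\label{ssHitchin}

We recall the geometry from \cite{Ngo} and \cite[\S2]{CZ}. Let $K$ be the canonical bundle of $X$, and fix a square root of $K$. Let $T,\check T$ be the dual Cartan tori and $W$ the Weyl group. Put $\mathfrak c=\mathfrak t^*/W=\check{\mathfrak t}/W$ and $A=H^0(X,\mathfrak c_K)$.

The stack $\M$ classifies $G$-bundles $E$ with $\varphi\in H^0(X,\ad(E)^*\otimes K)$. The stack $\check\M$ classifies $\check G$-bundles with a Higgs field in the adjoint bundle. Both are flat over $A$ \cite[\S2.2]{BD}. We write $\M^\sm$ for the smooth locus of $\M$.

The cameral cover $\pi\colon\tX\to X\times A$ is the pullback of $\check{\mathfrak t}_K\to\mathfrak c_K$. It is finite flat of degree $|W|$. The total space $\tX$ is smooth, because $K$ is globally generated. It carries a tautological $W$-equivariant section $\tau$ of $\check{\mathfrak t}\otimes\pi^*K$, which we also view as a $\check{\mathfrak t}$-valued $1$-form.

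The regular centralizer $J$ on $X\times A$ maps to the automorphism group of any Higgs bundle. There are homomorphisms
\[
j\colon J\to\pi_*T,\qquad \Nm\colon\pi_*T\to J,\qquad j\circ\Nm=\textstyle\prod_{w\in W}w .
\]
The Picard stack $\P$ of $J$-torsors is smooth over $A$ and acts on $\M$. The open substack $\M^\reg$ of everywhere regular Higgs fields is a $\P$-torsor, trivialized by the Kostant section $\kappa$. Over $A^\diamond$ the cameral curves are smooth and connected, and $\M=\M^\reg$. The same objects for $\check G$ are denoted $\check J,\check j,\check\Nm,\check\P,\check\kappa$.

Let $Q$ be the stack over $A$ of $\check T$-torsors of multidegree zero on the cameral curves. It is smooth over $A$ with geometrically irreducible fibres. Over $A^\diamond$ it is a gerbe over an abelian scheme. It acts on $\check\M$ through $\check\Nm$.

\begin{lemma}\label{LemCodim}
The complement of $\M^\reg$ in $\M$ has codimension at least $2$.
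\end{lemma}
\begin{proof}
Evaluation at two general points of $X$ is a surjection $A\to\mathfrak c\times\mathfrak c$. So the locus where the discriminant vanishes identically has codimension at least $2$ in $A$. For $a$ outside this locus, regular Higgs fields are dense in $\M_a$. Indeed, the modifications of a Higgs bundle at the zeros of the discriminant are parametrized by affine Springer fibres, in which regular points are dense \cite[\S\S3.10, 4.16]{Ngo}. Over $A^\diamond$ all Higgs fields are regular. We conclude by flatness.
\end{proof}

\begin{theorem}[\cite{DP12}, {\cite[\S3]{CZ}}]\label{TheoClassical}
Over $A^\diamond$, the components of $\P$ are indexed by $\pi_1(G)=X^*(Z(\check G))$. Each is a $Z(G)$-gerbe over a torsor under an abelian scheme. There is a bimultiplicative line bundle $P$ on $\P\times_A\check\P$ that makes $\P$ and $\check\P$ dual Picard stacks. For $u\in\P$, $\check u\in\check\P$, a $T$-torsor $L$ on the cameral curve and $N\in Q$, it satisfies
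\begin{equation}\label{eqAdjunction}
P(\Nm\,L,\check u)\cong\langle L,\check j\check u\rangle,\qquad P(u,\check\Nm\,N)\cong\langle ju,N\rangle .
\end{equation}
\end{theorem}

The first formula is the construction of the duality by pullback along the Abel--Jacobi map. The second follows from it. Its two sides are homomorphisms $Q\to\check\P$, and they agree after composing with $\check j$ because $j\circ\Nm=\prod w$. Their difference maps a gerbe over an abelian scheme to the kernel of $\check j$, which has affine fibres, so it is trivial.

For $\GL_n$ we take $P$ to be the Deligne pairing on the spectral curve. Then both formulas are the projection formula for the $n$ maps from the cameral curve to the spectral curve.

\subsection{The stack of $v$-torsors}\label{ssLoc}

\begin{definition}
For a smooth rigid space $Y$, let $\Loc(Y)$ be the groupoid of $v$-$\check G$-torsors $V$ on $X\times Y$ whose Sen operator has no component along $\Omega^1_Y$. The characteristic polynomial of $\theta_V\in\ad(V)\otimes K$ defines a map $\Loc\to A^\an$.
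\end{definition}

\begin{definition}
For $A'\to A^\an$ \'etale, let $\H(A')$ be the groupoid of $v$-$\check T$-torsors $\N$ on $\tX_{A'}$ that have Sen operator $\tau/|W|$ and degree zero. Degree zero means that, on each fibre over $A'(C)$, the Kummer class of $\N$ in $H^2(-,\check T[m])$ vanishes for all $m$ prime to $p$.
\end{definition}

\begin{proposition}\label{PropTorsor}
The stack $\H$ is a $Q$-torsor on the \'etale site of $A^\an$.
\end{proposition}
\begin{proof}
By Theorem \ref{TheoSenOperator}(1), two sections of $\H$ differ by an analytic $\check T$-torsor of multidegree zero. It remains to construct local sections.

Since $H^2(X,K^{-1})=0$, the Leray spectral sequence gives a class in $H^1_v(X,K^{-1}\otimes\O_v)$ that maps to $1\in H^0(X,K^{-1}\otimes\Omega^1_X)$. Pull it back to $\tX$ and multiply by $\tau/|W|$. Choosing a basis of $\check T$, we get classes $s\in H^1_v(\tX,\O_v)$ whose images in $\Omega^1_{\tX}$ are the coordinates of $\tau/|W|$. Suppose that each $s$ lifts along
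\[
1\to\mu_{p^\infty}\to1+\O_v^{\circ\circ}\xrightarrow{\log}\O_v\to0 .
\]
The lifts have the required Sen operator by Theorem \ref{TheoSenOperator}(3). They have degree zero because $1+\O_v^{\circ\circ}$ is uniquely $m$-divisible for $m$ prime to $p$.

So we must show that the obstruction vanishes in $R^2f_*\mu_{p^\infty}$, where $f\colon\tX\to A$. By \cite[3.7.2]{Hub} and proper base change, the stalk of this sheaf at a geometric point with residue field $C'$ is $H^2(S,\mu_{p^\infty})$. Here $S$ is the normalization of the reduced fibre over $C'$. The primitive comparison theorem \cite{SchHodge} gives $H^1_v(S,\O_v)=H^1(S,\Z_p)\otimes C'$. The module $H^1(S,\Z_p)$ is finite free and $\log\colon1+\mathfrak m_{C'}\to C'$ is surjective. Hence every class in $H^1_v(S,\O_v)$ lifts, and the obstruction vanishes in all stalks.
\end{proof}

\begin{proposition}[cf.\ \cite{HX}]\label{PropLoc}
Each $\N\in\H(A')$ defines an isomorphism $\check m\mapsto\N\cdot\check m$ from $\check\M^\an_{A'}$ to $\Loc_{A'}$, as stacks on smooth rigid spaces. For $N\in Q(A')$ one has $(N\otimes\N)\cdot\check m=\N\cdot(N\cdot\check m)$.
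\end{proposition}
\begin{proof}
Let $R$ be the Weil restriction of $\check T$ along $\pi$. We first view $\N$ as a $v$-$R$-torsor on $X\times A'$. \'Etale locally, choose a toric coordinate $z$ of $X$ and write $\tau/|W|=\xi\,d\log z$ with $\xi\in\mathrm{Lie}\,R$. After taking roots of $z$ we may assume that $\xi$ is divisible by $p^2$. The character $\gamma\mapsto\exp(\gamma\xi)$ pushes the tower of roots of $z$ to a $v$-$R$-torsor $\mathcal R_z$.

This torsor is given by invertible modules over $\pi_*\O\otimes\O_v$, whose Sen operators are the coordinates of $\tau/|W|$ by Lemma \ref{LemTwist}. So any two $\mathcal R_z$ differ by an analytic torsor and are locally isomorphic. The $v$-$R$-torsors locally isomorphic to the $\mathcal R_z$ thus form an \'etale gerbe on $X\times A'$ banded by $\pi_*\check T$. Since $\pi$ is finite, so do the $v$-$\check T$-torsors on $\tX$ with Sen operator $\tau/|W|$. Pushout along $\pi^*R\to\check T$ is a morphism between these gerbes, hence an equivalence.

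Let $Y\to A'$ be given, with $Y$ a smooth rigid space. Consider pairs $(V,\varphi)$, where $V$ is a $v$-$\check G$-torsor on $X\times Y$ and $\varphi\in H^0(\ad(V)\otimes K)$ has the given characteristic polynomial. The homomorphism $R\to\check J\to\mathrm{Aut}(V,\varphi)$ lets us twist such pairs by $\N^{\pm1}$. Its derivative sends $\tau/|W|$ to $\varphi$, because $\sum_ww(\tau/|W|)=\tau$ and the tautological section of $\mathrm{Lie}\,\check J$ maps to the Higgs field \cite[\S2.7]{CZ}.

Apply Lemma \ref{LemTwist} in a faithful representation. If $\theta_V=c\varphi$ for a scalar $c$, then the twist by $\N^{\pm1}$ has Sen operator $(c\pm1)\varphi$. So twisting by $\N$ identifies the pairs with $\theta_V=0$ and the pairs with $\theta_V=\varphi$. The former are the points of $\check\M^\an$, and the latter are the points of $\Loc$. The last assertion is the associativity of twisting.
\end{proof}

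\subsection{Splitting the Simpson gerbe}\label{ssSplitting}

For a family $(E,\varphi)$ on $X\times Y$ with $Y$ smooth, the Liouville form of $\M=T^*\Bun_G$ pulls back to
\[
\lambda=\textstyle\int_X\langle\varphi\wedge\mathrm{at}(E)\rangle .
\]
Here $\mathrm{at}(E)$ is the Atiyah class, whose component along $\Omega^1_Y$ is the Kodaira--Spencer class. This formula fixes the sign in Serre duality. We put $\Simp=\mathscr G(\lambda)$ on $\M^\sm$.

\begin{lemma}\label{LemLiouville}
For a map $u\colon Y\to\P|_{A^\diamond}$ with $Y$ smooth, the Liouville form of $u\cdot\kappa$ is
\[
\lambda(u\cdot\kappa)=\tfrac1{|W|}\textstyle\int_{\tX}\langle\tau\wedge c_1(ju)\rangle .
\]
\end{lemma}
\begin{proof}
Let $(E,\varphi)$ be a family of regular Higgs bundles. On the cameral curve, $\pi^*E$ has a canonical Borel reduction $E_B$ such that $\pi^*\varphi$ kills the nilpotent radical and induces $\tau$ on $\mathfrak t$. Let $E_T$ be the associated $T$-torsor. The class $\mathrm{at}(\pi^*E)$ is the image of $\mathrm{at}(E_B)$, which maps to $c_1(E_T)$. Hence
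\[
|W|\,\lambda(E,\varphi)=\textstyle\int_{\tX}\pi^*\langle\varphi\wedge\mathrm{at}(E)\rangle=\int_{\tX}\langle\tau\wedge c_1(E_T)\rangle .
\]
By the definition of $j$ we have $(u\cdot\kappa)_T=ju\otimes\kappa_T$. The bundle underlying $\kappa$ is pulled back from $X$, so $\lambda(\kappa)=0$. Subtract the formula for $\kappa$ from the formula for $u\cdot\kappa$.
\end{proof}

The classical Deligne pairing defines a line bundle $\B(u\cdot\kappa,N)=\langle ju,N\rangle$ on $\M^\reg\times_AQ$. By Lemma \ref{LemCodim} it extends uniquely to $\M^\sm\times_AQ$, additively in $N$. For $N\in Q(A')$ we write $\B(N)$ for the resulting line bundle on $\M^\sm_{A'}$.

\begin{theorem}\label{TheoSplitting}
Each $\N\in\H(A')$ defines a splitting $\B(\N)$ of $\Simp$ on $\M^\sm_{A'}$. There are natural isomorphisms $\B(N\otimes\N)\cong\B(N)\otimes\B(\N)$ for $N\in Q(A')$, compatible with products in $Q$. In particular $\Simp$ splits \'etale locally on the whole of $A^\an$.
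\end{theorem}
\begin{proof}
On a smooth chart $Y$ of $\M^\reg_{A'}$ put $\B(\N)=\langle ju,\N\rangle$, using Proposition \ref{PropDeligne} for the curve $\tX_Y\to Y$. By Lemma \ref{LemCodim} and Proposition \ref{PropPurity}, this $v$-line bundle extends uniquely to $\M^\sm_{A'}$, together with its additivity isomorphisms. Over $A^\diamond$ its Sen operator is $\lambda$, by Proposition \ref{PropDeligne}(3) and Lemma \ref{LemLiouville}. This locus is dense, so the Sen operator is $\lambda$ everywhere. The last assertion follows from Proposition \ref{PropTorsor}.
\end{proof}

\subsection{The equivalence}\label{ssEquivalence}

Let $U\subset A$ be a non-empty Zariski open subset. Let $\M'\subset\M^\sm|_U$ and $\check\M'\subset\check\M^\sm|_U$ be connected open substacks. We assume that each is a gerbe, banded by the centre of the group, over a scheme proper over $U$. We also assume that $\check\M'$ is stable under $Q$.

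By Proposition \ref{PropLoc}, $\check\M'$ corresponds to an open substack $\Loc'\subset\Loc$ that is independent of $\N$. Sheaves on $\Loc'$ are defined by \'etale descent on $U$.

The stack $\mathcal Z=\M'\times_U\check\M'$ is a local complete intersection, by flatness of the Hitchin maps. It is smooth over the regular locus of $\M'$. So it is normal by Lemma \ref{LemCodim}.

\begin{definition}\label{DefPoincare}
A \emph{Poincar\'e sheaf} is a reflexive coherent sheaf $\overline P$ of rank one on the algebraic stack $\mathcal Z$ such that, over $U\cap A^\diamond$, there is an isomorphism
\begin{equation}\label{eqEquivariance}
\overline P(m,N\cdot\check m)\cong\overline P(m,\check m)\otimes\B(m,N)
\end{equation}
on $\mathcal Z\times_AQ$. It is \emph{invertible} if it has an inverse for convolution over $U$ that is a bounded coherent complex.
\end{definition}

By \eqref{eqAdjunction}, any reflexive extension of $P$ is a Poincar\'e sheaf. We write $e$ and $d$ for the characters by which $Z(G)$ and $Z(\check G)$ act on $\overline P$.

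\begin{lemma}\label{LemEquivariance}
There is a unique isomorphism \eqref{eqEquivariance} over all of $U$ that is the identity along the unit section of $Q$. It satisfies the cocycle condition.
\end{lemma}
\begin{proof}
Over $A^\diamond$, the stack $Q$ is a gerbe over an abelian scheme. So units on $\mathcal Z\times_AQ$ and $\mathcal Z\times_AQ\times_AQ$ come from $\mathcal Z$ there. This gives the normalization, uniqueness and the cocycle condition over $U\cap A^\diamond$.

Both sides of \eqref{eqEquivariance} are reflexive of rank one on the normal stack $\mathcal Z\times_AQ$, and the normalized isomorphism is a rational map between them. Its divisor lies over $U\setminus A^\diamond$. Since $Q\to A$ is smooth with geometrically irreducible fibres, this divisor is pulled back from $\mathcal Z$. It vanishes along the unit section, so it is zero.
\end{proof}

\begin{theorem}\label{TheoTransfer}
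A Poincar\'e sheaf $\overline P$ determines an $\Simp$-twisted coherent sheaf $\K$ on $\M'\times_U\Loc'$ such that, for every local section $\N$ of $\H$,
\begin{equation}\label{eqKernel}
\K(m,\N\cdot\check m)=\overline P(m,\check m)\otimes\B(\N)(m).
\end{equation}
If $\overline P$ is invertible, the integral transform with kernel $\K$ is an equivalence
\[
\D(\Loc')_{-d}\xrightarrow{\ \sim\ }\D(\M',\Simp)_e .
\]
\end{theorem}
\begin{proof}
For $\N\in\H(A')$, Proposition \ref{PropLoc} and Theorem \ref{TheoSplitting} show that \eqref{eqKernel} defines a twisted sheaf $\K_\N$ over $A'$. Any other section has the form $\N'=N\otimes\N$, and then
\[
\K_\N(m,\N'\cdot\check m)=\overline P(m,N\cdot\check m)\otimes\B(\N)\cong\overline P(m,\check m)\otimes\B(N)\otimes\B(\N)\cong\K_{\N'}(m,\N'\cdot\check m).
\]
These isomorphisms satisfy the cocycle condition, by Lemma \ref{LemEquivariance} and Theorem \ref{TheoSplitting}. By Proposition \ref{PropTorsor} the sheaves $\K_\N$ descend to $\K$.

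The integral transform commutes with \'etale restriction on $U^\an$, and both categories satisfy \'etale descent. So we may assume that a section $\N$ exists. The transform is then the composite of three functors: pullback along $\check m\mapsto\N\cdot\check m$, the transform with kernel $\overline P^\an$, and tensoring with $\B(\N)$. The first and the last are equivalences. By GAGA for proper direct images, the two convolution identities for $\overline P$ and its inverse remain true after analytification. By base change and the projection formula, the middle functor is an equivalence too.
\end{proof}

We label the components $\M^d$ and $\check\M^e$ so that the Kostant sections have degree $0$. Let $\Loc^e$ correspond to $\check\M^e$.

\begin{theorem}\label{TheoMain}
There are equivalences $\D(\Loc^e|_U)_{-d}\cong\D(\M^d|_U,\Simp)_e$ in the following cases.
\begin{enumerate}
\item $G$ is arbitrary, $U=A^\diamond$, $d\in\pi_1(G)$ and $e\in\pi_1(\check G)$.
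\item $G=\GL_n$, $U$ is the locus of integral spectral curves, and $d,e\in\Z$.
\item $G=\GL_n$, $U$ is the locus of reduced spectral curves, $d$ and $e$ are prime to $n$, and $\M^d,\check\M^e$ are replaced by their stable loci.
\end{enumerate}
In cases (1) and (2), their product over $(d,e)$ is an equivalence $\D(\Loc|_U)\cong\D(\M|_U,\Simp)$.
\end{theorem}
\begin{proof}
By Theorem \ref{TheoTransfer} it suffices to exhibit an invertible Poincar\'e sheaf of weights $(e,d)$.

In case (1) take $P$. It is invertible by Fourier--Mukai duality for dual Picard stacks \cite[Appendix A]{CZ}.

In cases (2) and (3), the stacks are smooth $\mathbb G_m$-gerbes over the relative compactified Jacobians of the spectral curves. In case (3) these are fine compactified Jacobians. They are stable under $Q$, which acts by line bundles of multidegree zero. The Deligne pairing extends to a maximal Cohen--Macaulay sheaf on their fibre product, flat over both factors, whose integral transform is an equivalence. This is the theorem of Arinkin \cite{Ari} for integral planar curves, and of Melo--Rapagnetta--Viviani \cite{MRV} for reduced planar curves. For the relative form with gerbes, in which the inverse kernel is the shifted relative dual, see \cite[\S4]{MSY} and \cite{GS}. A maximal Cohen--Macaulay sheaf on a normal stack is reflexive.
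\end{proof}

We now work over $A^\diamond$, with $\overline P=P$. There $\K$ is a $v$-line bundle with Sen operator $\lambda$. For a coweight $\mu$ of $T$, let
\[
h_\mu\colon\tX\times_A\M\to\M,\qquad(x,m)\mapsto\Nm\big(\mu(\O(x))\big)\cdot m
\]
be the abelianized Hecke correspondence of \cite{DP12}. For $\GL_n$ and $\mu=(1,0,\dots,0)$ it tensors a line bundle on the spectral curve by the image of $x$. This is the conormal correspondence of the usual Hecke stack, as in \cite{BB}.

For $V\in\Loc$, the local isomorphisms from $\check\kappa$ to $(V,\theta_V)$ form a $v$-$\check J$-torsor. Applying $\check j$ gives a $v$-$\check T$-torsor $\mathcal V$ on $\tX\times_A\Loc$. For $\GL_n$, its components are the eigenlines of the Sen operator of the universal $v$-bundle, normalized by the Kostant section.

\begin{proposition}\label{PropHecke}
On $\tX\times_A\M\times_A\Loc$, over $A^\diamond$, there is an isomorphism $h_\mu^*\K\cong\K\otimes\mu(\mathcal V)$.
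\end{proposition}
\begin{proof}
Choose $\N$ locally. Write $m=u\cdot\kappa$ and $V=\N\cdot\check u\cdot\check\kappa$, so that $\mathcal V=\check j\check u\otimes\check j\check\Nm\,\N$. Put $\delta=\Nm(\mu(\O(x)))$. By \eqref{eqKernel} and additivity,
\[
h_\mu^*\K\otimes\K^{-1}=P(\delta,\check u)\otimes\langle j\delta,\N\rangle .
\]
The first factor is $\mu(\check j\check u)_x$ by \eqref{eqAdjunction}. Since $j\delta=\bigotimes_w(w\mu)(\O(wx))$, Proposition \ref{PropDeligne}(2) identifies the second factor with $\bigotimes_w(w\mu)(\N)_{wx}=\mu(\check j\check\Nm\,\N)_x$. This gives the isomorphism locally.

The second identification is additive in $\N$. So replacing $\N$ by $N\otimes\N$ changes the isomorphism by the value at $N$ of an algebraic unit on $\tX\times_A\M\times_A\check\M\times_AQ$. This unit is $1$ along the unit section of $Q$, hence everywhere. The local isomorphisms therefore glue.
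\end{proof}

\subsection{Application: the Sen spectrum of \'etale Hecke eigensheaves}\label{ssApplication}

For a dominant coweight $\mu$, let $V_\mu$ be the irreducible representation of $\check G$ with highest weight $\mu$, and $\wt(\mu)$ its set of weights. Let $\Hk_{\le\mu}$ be the Hecke stack of triples $(E',E,x)$ in relative position at most $\mu$. We normalize it so that, for a torus, position $\mu$ means $E=E'\otimes\mu(\O(x))$. Put $q(E',E,x)=E$ and $f(E',E,x)=(E',x)$.

Let $\sigma\colon\pi_1(X)\to\check G(\Lambda)$ be continuous. By a \emph{Hecke eigensheaf} we mean a constructible $\Lambda$-complex $\F$ on $\Bun_G$ such that $Rf_*(q^*\F\otimes\mathrm{IC}_\mu)\cong\F\boxtimes V_{\mu,\sigma}$ up to shift, for all $\mu$. No compatibility between these isomorphisms is needed.

Suppose that $\F$ is a shift of a local system $\mathbb L$ on an open substack $\mathcal U$. By naturality, the Sen eigenvalues of $\mathbb L$ on a smooth chart of $\mathcal U$ kill vertical tangent vectors. So the Sen spectrum at $E\in\mathcal U(C)$ is a finite set of Higgs fields on $E$.

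\begin{theorem}\label{TheoSen}
Every Higgs field $\varphi$ in the Sen spectrum of $\mathbb L$ at $E\in\mathcal U(C)$ has characteristic polynomial $a(\sigma)$.
\end{theorem}
\begin{proof}
Fix $x\in X(C)$ and a local coordinate $t$ at $x$, which trivializes $K_x$. Let $b,b'\in\mathfrak t^*$ represent the values at $x$ of $a(\sigma)$ and of the characteristic polynomial of $\varphi$. The Sen spectrum of $V_{\mu,\sigma}$ at $x$ is $b(\wt(\mu))$. We must show that $b\in Wb'$. We identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form.

\emph{Step 1: critical points.} Choose a resolution of the Schubert variety that is an isomorphism over the open stratum and is equivariant for $G[[t]]$ and for changes of coordinate. Twisting it by $E$ gives a resolution of $\Hk_{\le\mu}$. We still write $f,q$ for the maps from the resolution; $f$ is proper and $q$ is smooth. By the decomposition theorem, $Rf_*q^*\F$ is a direct sum of shifts of the sheaves $\F\boxtimes V_{\eta,\sigma}$ with $\eta\le\mu$, and $\eta=\mu$ occurs.

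We apply Proposition \ref{PropDirect} to $q^*\F$, after base change to a chart of $\Bun_G\times X$. The point is $y=(E',x)$ and the covector is $\zeta=(\varphi',\xi)$. Consider a point of $f^{-1}(y)$ lying over $(E',E'',x)$. \'Etale locally, $q$ factors through a smooth map to a chart of $\Bun_G$ with tangent space $H^1(X,\ad E'')$. So the point is non-critical unless $f^*\zeta$ kills all tangent vectors along the fibre of $q$.

Trivialize $E''$ on the formal disc so that $E''=E'\otimes\eta(\O(x))$ there, for some $\eta\in\wt(\mu)$. Two kinds of tangent vectors along the fibre of $q$ lift to the resolution, and they span the tangent space to this fibre on the open stratum.
\begin{itemize}
\item The vectors $v\in\mathfrak g[[t]]$ acting on the modification. On them $f^*\zeta$ is $\pm\mathrm{Res}\langle\varphi',v\rangle$.
\item The translation of $x$ together with the modification. On it $f^*\zeta$ is $\xi-\mathrm{Res}\,t^{-1}\langle\varphi',\eta\rangle$, with the sign given by \eqref{eqIntegral}.
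\end{itemize}
Hence the point is non-critical unless
\begin{equation}\label{eqCritical}
\varphi'\text{ has no pole on }E''\quad\text{and}\quad\xi=\langle\varphi'(x),\eta\rangle .
\end{equation}
If $\varphi'$ has no pole on $E''$, then $\varphi'(x)$ lies in a parabolic subalgebra in whose Levi factor $\eta$ is central. So $\langle\varphi'(x),\eta\rangle$ is the value of a Weyl conjugate of $\eta$ on a representative of the semisimple part of $\varphi'(x)$.

\emph{Step 2: for all dominant $\mu$,}
\begin{equation}\label{eqFirst}
b(\wt(\mu))\subset b'(\wt(\mu)).
\end{equation}
Take $E'=E$, $\varphi'=\varphi$ and $\xi\in b(\wt(\mu))$. Then $\zeta$ lies in the Sen spectrum of $\mathbb L\boxtimes V_{\mu,\sigma}$ at $y$. Lemma \ref{LemNonvanishing} gives $\mathcal C(Rf_*q^*\F,\E_\zeta)_y\ne0$. By Proposition \ref{PropDirect}(1), some point of $f^{-1}(y)$ satisfies \eqref{eqCritical}. Hence $\xi\in b'(\wt(\mu))$.

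\emph{Step 3.} Let $M$ be the centralizer of $b'$. Let $\eta$ be a central coweight of $M$, with dominant conjugate $\mu$. We claim that
\begin{equation}\label{eqSecond}
\langle b',\eta\rangle\in b(\wt(\mu)).
\end{equation}
Trivialize $E$ at $x$ so that $\varphi(x)$ has semisimple part $b'$. Then $\ad\,\varphi(x)$ is invertible on $\mathfrak m^\perp$. By Hensel's lemma we can extend the trivialization to the formal disc so that $\varphi\in\mathfrak m[[t]]\,dt$. Let $E'$ be the modification with $E=E'\otimes\eta(\O(x))$ on the disc. Since $\eta$ is central in $M$, the field $\varphi$ extends to a Higgs field $\varphi'$ on $E'$. Put $\xi=\langle b',\eta\rangle$ and $z=(E',E,x)$, a point of the open stratum.

We have $f^*\zeta=q^*\varphi$ at $z$. Indeed, both sides vanish along the fibre of $q$, by Step 1. They also agree on the deformations obtained by regluing at a point other than $x$, and these span $H^1(X,\ad E)$. So $f^*\zeta$ lies in the Sen spectrum of $q^*\mathbb L$ at $z$.

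Consider the closed locus in $f^{-1}(y)$ where $\varphi'$ has no pole. As $\eta$ is central in $M$, the tangent space of $f^{-1}(y)$ at $z$ embeds in $\mathfrak m^\perp((t))/\mathfrak m^\perp[[t]]$. The tangent space of the closed locus is the kernel of $\ad\,\varphi$ on this subspace, which is zero. So $z$ is isolated in this locus, and Proposition \ref{PropDirect}(2) applies.

It follows that $\mathcal C(\F\boxtimes V_{\eta',\sigma},\E_\zeta)_y\ne0$ for some dominant $\eta'\le\mu$. Apply Lemma \ref{LemVanishing} to the pullback of $\F$ and the $v$-bundle $V_{\eta',\sigma}\otimes\E_\zeta$, with the coordinate $t$ of $X$. It shows that $\xi\in b(\wt(\eta'))\subset b(\wt(\mu))$. This proves \eqref{eqSecond}.

\emph{Step 4.} Fix a $W$-invariant positive definite form on $X^*(T)_\Q$. Let $\ell\colon C\to\Q$ be $\Q$-linear, and put $\beta=\ell(b)$ and $\beta'=\ell(b')$ in $X^*(T)_\Q$. By \eqref{eqFirst}, $\langle\beta,\eta\rangle\le\max_w\langle w\beta',\eta\rangle$ for all coweights $\eta$. So $\beta$ lies in the convex hull of $W\beta'$.

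Let $\eta$ be an integral positive multiple of the vector dual to $\beta'$. It is fixed by the Weyl group of $M$, so it is central in $M$. By \eqref{eqSecond}, $|\beta'||\eta|=\langle\beta',\eta\rangle\le|\beta||\eta|$. Hence $|\beta|\ge|\beta'|$. The set $W\beta'$ lies on a sphere, so $\beta\in W\beta'$.

Thus $\Hom_\Q(C,\Q)$ is the union of the finitely many subspaces $\{\ell:\ell(b)=\ell(wb')\}$. It must equal one of them, so $b=wb'$ for some $w$.
\end{proof}

\begin{corollary}\label{CorSen}
Assume that $a=a(\sigma)\in A^\diamond$, that $\mathcal U$ is connected and that $\mathbb L\ne0$. Put $\Sigma=\M_a\times_{\Bun_G}\mathcal U$.
\begin{enumerate}
\item The Sen spectrum of $\mathbb L$ is $\Sigma$. In particular $\rho\colon\Sigma\to\mathcal U$ is finite.
\item Over the dense open substack where $\rho$ is \'etale, $\mathbb L\otimes_\Lambda\O_v=\rho_*\mathcal W$ for a $v$-vector bundle $\mathcal W$. Hence $\deg\rho$ divides the rank of $\mathbb L$.
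\item If the rank of $\mathbb L$ equals $\deg\rho$, then $\mathcal W$ is the tensor product of the eigensheaf $\K(-,\sigma)$ of Proposition \ref{PropHecke} with an analytic line bundle.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that $\mathcal U$ is quasi-compact. Choose a chart $Y\to\mathcal U$ that is a torsor under a connected group, for instance by level structures. The Sen spectrum is a closed analytic subset of $T^*Y$, finite and surjective over $Y$. By Theorem \ref{TheoSen} it lies in $\Sigma\times_{\mathcal U}Y$. By Theorem \ref{TheoClassical}, the latter variety is smooth and irreducible of dimension $\dim Y$. Its analytification is irreducible too, which proves (1).

For (2), decompose $\mathbb L\otimes_\Lambda\O_v$ into generalized eigenbundles of the Sen operator. In case (3), $\mathcal W$ is a $v$-line bundle whose Sen operator is the tautological eigenvalue $\lambda$. The same holds for $\K(-,\sigma)$. Their quotient is analytic by Theorem \ref{TheoSenOperator}(1).
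\end{proof}

\begin{remark}
For the standard eigensheaf of an irreducible $\sigma$, the rank in (3) is the one predicted by its characteristic cycle. We neither use nor prove this, and we do not determine the analytic line bundle in (3).
\end{remark}

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[ALRS]{ALRS} J. Ansch\"utz, A.-C. Le Bras, J. E. Rodr\'iguez Camargo, P. Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

\bibitem[And]{And} G. Andreychev, \emph{Pseudocoherent and perfect complexes and vector bundles on analytic adic spaces}, arXiv:2105.12591.

\bibitem[Ari]{Ari} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

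\bibitem[BB]{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[Bha]{Bha} B. Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.

\bibitem[CZ]{CZ} T.-H. Chen, X. Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. 153 (2017).

\bibitem[Del]{Del} P. Deligne, \emph{La formule de dualit\'e globale}, SGA 4, Expos\'e XVIII.

\bibitem[DP09]{DP09} R. Donagi, T. Pantev, \emph{Geometric Langlands and non-abelian Hodge theory}, Surv. Differ. Geom. 13 (2009).

\bibitem[DP12]{DP12} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem[DPS]{DPS} R. Donagi, T. Pantev, C. Simpson, \emph{Twistor Hecke eigensheaves in genus 2}, arXiv:2403.17045.

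\bibitem[Fal]{Fal} G. Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[Gro]{Gro} M. Groechenig, \emph{Moduli of flat connections in positive characteristic}, Math. Res. Lett. 23 (2016).

\bibitem[GS]{GS} M. Groechenig, S. Shen, \emph{Complex $K$-theory of moduli spaces of Higgs bundles}, arXiv:2212.10695.

\bibitem[Heu22]{HeuLine} B. Heuer, \emph{Line bundles on rigid spaces in the $v$-topology}, Forum Math. Sigma 10 (2022).

\bibitem[Heu25]{HeuSimpson} B. Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025).

\bibitem[HX]{HX} B. Heuer, D. Xu, \emph{$p$-adic non-abelian Hodge theory for curves via moduli stacks}, arXiv:2402.01365.

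\bibitem[Hub]{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[KST]{KST} M. Kerz, S. Saito, G. Tamme, \emph{Towards a non-archimedean analytic analog of the Bass--Quillen conjecture}, arXiv:1608.00703.

\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians II}, Geom. Topol. 23 (2019).

\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).

\bibitem[Ng\^o]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[NY]{NY} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

\bibitem[RC22]{RCSen} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.

\bibitem[RC24]{RCdR} J. E. Rodr\'iguez Camargo, \emph{The analytic de Rham stack in rigid geometry}, arXiv:2401.07738.

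\bibitem[RC25]{RCCartier} J. E. Rodr\'iguez Camargo, \emph{Cartier duality for gerbes of vector bundles}, arXiv:2512.24967.

\bibitem[Sch13a]{SchHodge} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Sch13b]{SchSurvey} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

\bibitem[Tod]{Tod} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

\end{thebibliography}

\end{document}
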